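# The disc majorizes: Putnam's inequality on Bergman spaces and a Borchardt identity for planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, among all planar domains of given area, the disc maximizes the sum of the $N$ largest eigenvalues of the self-commutator of the Bergman shift, for every $N$. We also prove the Bell–Ferguson–Lundberg conjecture $\|[T_\psi^*,T_\psi]\|\le \operatorname{Area}(\psi(\Omega))/2\pi$ for every domain and every bounded analytic symbol, with area counted without multiplicity. The main tool is an extension of Borchardt's determinant–permanent identity to multiply connected domains. The same identity extends the Peres–Virág theorem on zeros of Gaussian analytic functions to such domains.

## 1. Introduction

Let $\Omega\subset\mathbb C$ be a domain. Write $|\cdot|$ for area and $dA=dx\,dy/\pi$. Let $A^2(\Omega)\subset L^2(\Omega,dA)$ be the Bergman space, with orthogonal projection $P$ and reproducing kernel $K$. For a nonconstant holomorphic function $\psi$ on $\Omega$, put
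$$
\mathcal D=\int_\Omega|\psi'|^2\,dA,\qquad \delta=\inf_{h\text{ holomorphic}}\ \sup_\Omega|\bar\psi-h| .
$$
The Ahlfors–Beurling estimate [AB], reproved in Lemma 5, gives $\delta^2\le|\psi(\Omega)|/\pi\le\mathcal D$.

If $\delta<\infty$, choose $h$ with $\bar\psi-h$ bounded and define the Hankel operator
$$
Hf=H_{\bar\psi}f=(I-P)\big((\bar\psi-h)f\big),\qquad f\in A^2(\Omega).
$$
It does not depend on $h$, since $Hf$ is the solution of $\bar\partial U=\overline{\psi'}f$ of least $L^2$ norm. If $\psi$ is bounded and $T_\psi$ is multiplication by $\psi$ on $A^2(\Omega)$, then $H^*H=[T_\psi^*,T_\psi]$.

Let $\Sigma_N$ be the supremum of $\sum_j\|Hf_j\|^2$ over orthonormal families with at most $N$ elements. If $H$ is compact, then $\Sigma_N=\lambda_1+\dots+\lambda_N$, where $\lambda_1\ge\lambda_2\ge\cdots$ are the eigenvalues of $H^*H$. For $\psi=z$ on the unit disc $\mathbb D$,
$$
\lambda_n=\frac1{n(n+1)},\qquad \Sigma_N=\frac N{N+1}.
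$$

### Previous results

Putnam's inequality [Pu] bounds $\|[T_\psi^*,T_\psi]\|$ by $1/\pi$ times the area of the spectrum. Axler and Shapiro [AS] derived it from the bound $\|H\|\le\delta$. Bell, Ferguson and Lundberg [BFL] conjectured that on the Bergman space
$$
\|[T_\psi^*,T_\psi]\|\le \frac{|\psi(\Omega)|}{2\pi}.\tag{1}
$$

Olsen and Reguera [OR] proved $\|H\|^2\le\mathcal D/2$ for simply connected $\Omega$. They also treated the standard weighted spaces, which we do not consider. Their theorem gives (1) when $\Omega$ is simply connected and $\psi$ is univalent.

Fleeman and Khavinson [FK] studied equality in that setting. They pointed out that $\mathcal D$ counts area with multiplicity. They asked for the bound without multiplicity, and for a study of finitely connected domains.

For simply connected $\Omega$ one also has $\sum_n\lambda_n=\mathcal D$ [AFP]. I know of no earlier proof of (1) in general, and of no sharp bound for $\Sigma_N$ with $1<N<\infty$, even for simply connected domains.

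### New results

For a set $W$ of finite positive area, let
$$
\alpha(W)=\min\{|W\triangle B|/|W| : B\text{ a disc},\ |B|=|W|\}
$$
be its Fraenkel asymmetry.

**Theorem A.** *Let $\Omega\subset\mathbb C$ be any domain, and let $\psi$ be nonconstant and holomorphic on $\Omega$ with $\delta<\infty$. For every $N\ge1$,*
$$
\Sigma_N\le\left(\frac1{\min(\mathcal D,N\delta^2)}+\frac1{N\delta^2}\right)^{-1}.\tag{2}
$$
*Moreover:*

**(a)** *$\|H\|^2\le\delta^2/2\le|\psi(\Omega)|/2\pi$. In particular, (1) holds.*

**(b)** *If $\mathcal D<\infty$, then $H$ is Hilbert–Schmidt and*
$$
\lambda_1+\dots+\lambda_N\le\frac N{N+1}\,\mathcal D\qquad\text{for all }N\ge1.\tag{3}
$$

**(c)** *Suppose $W=\psi(\Omega)$ has finite area, and put $\kappa=(1-\alpha(W)^2/16)^2$. Then*
$$
\|H\|^2\le\kappa\,\frac{|W|}{2\pi},\qquad \Sigma_N\le\frac{N\kappa}{N\kappa+1}\,\mathcal D .
$$

**(d)** *If equality holds in (3) for some $N$, then $\psi$ maps $\Omega$ conformally onto a disc minus a relatively closed set $Q$ of area zero. Equality holds for $N=1$ exactly when, in addition, $Q$ is polar. In that case it holds for all $N$.*

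For $\psi=z$ we have $\mathcal D=|\Omega|/\pi$, so (3) says that the disc maximizes every partial sum of eigenvalues. By the standard property of weak majorization, (3) implies
$$
\sum_n\Phi(\lambda_n)\le\sum_n\Phi\Big(\frac{\mathcal D}{n(n+1)}\Big)
$$
for every increasing convex $\Phi$ with $\Phi(0)=0$. This gives the sharp bound for every Schatten norm $\|H\|_{S_p}$ with $p\ge2$.

The family (3) connects two classical inequalities.

* **$N=1$.** The torsional rigidity satisfies $\rho(\Omega)\le|\Omega|\,\|H_{\bar z}\|^2$ [BFL]. So (3) gives Saint-Venant's inequality $\rho(\Omega)\le|\Omega|^2/2\pi$. Corollary 6 is a quantitative form.
* **$N\to\infty$.** For a smooth Jordan domain and $\psi=z$, the trace formula of [AFP] turns (3) into $(N+1)\sum_{n>N}\lambda_n\ge|\Omega|/\pi$. Since $\sqrt{\lambda_n}\sim\operatorname{Per}(\Omega)/(2\pi n)$ [BEMN], the limit is the isoperimetric inequality $\operatorname{Per}(\Omega)^2\ge4\pi|\Omega|$.

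Theorem A rests on an identity between reproducing kernels. Call $\Omega$ *regular* if it is bounded and its boundary consists of $g+1$ disjoint real-analytic Jordan curves. Fix points $a_1,\dots,a_g\notin\overline\Omega$, one in each hole. For $t\in\mathbb R^g$, let $S_t$ be the Szegő kernel of $\Omega$ for the boundary measure
$$
\prod_{k=1}^g|\zeta-a_k|^{2t_k}\,\frac{|d\zeta|}{2\pi}.
$$

**Theorem B.** *If $\Omega$ is regular, then for all $N$ and all $z_1,\dots,z_N,w_1,\dots,w_N\in\Omega$,*
$$
\det[K(z_i,w_j)]=\int_{[0,1]^g}\det[S_t(z_i,w_j)]\ \operatorname{per}[S_{-t}(z_i,w_j)]\,dt .
$$

Here $\operatorname{per}$ is the permanent. For the disc this is Borchardt's identity [Bo]. The case $N=1$ can also be deduced from Fay's theta-function formula for a product of two Szegő kernels [Fa]. Our proof uses neither result.

Peres and Virág [PV] proved that the zeros of the Gaussian analytic function with covariance $(1-z\bar w)^{-1}$ form the determinantal point process with the Bergman kernel of $\mathbb D$. On an annulus, Katori and Shirai [KS] found that the Szegő covariances give permanental-determinantal processes instead. Abreu [Ab] showed that the Peres–Virág function is the only nondegenerate Gaussian analytic function with Hermitian determinantal zeros, up to a zero-free factor and an injective change of variable. The theorem nevertheless extends once the weight is made random.

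**Theorem C.** *Let $\Omega$ be regular. Choose $t$ uniformly in $[0,1]^g$. Given $t$, let $f$ be the centred Gaussian analytic function with covariance $S_t$. Then the zeros of $f$ form the determinantal point process with kernel $K$ with respect to $dA$.*

Theorem B embeds the $N$-th exterior power of the Bergman space in an average of products of an exterior power and a symmetric power of Hardy spaces. These two factors produce the two terms in (2).

## 2. Weighted Szegő kernels

In Sections 2 and 3, $\Omega$ is regular. Inner products are linear in the first variable. Put $ds=|d\zeta|/2\pi$ and let $\nu$ be the outer unit normal, so that $d\zeta/(2\pi i)=\nu\,ds$.

Let $\mathcal O$ be the space of functions holomorphic near $\overline\Omega$, and let $E^2$ be its closure in $L^2(\partial\Omega,ds)$. Let $\mathcal U$ be the space of real functions harmonic near $\overline\Omega$, and put
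$$
u_t=\sum_k t_k\log|z-a_k|^2\in\mathcal U .
$$
We use the following classical facts; see [Be] and [Du].

* **(F1)** $\mathcal O$ is dense in $A^2(\Omega)$. The Cauchy integral identifies $E^2$ with a space of holomorphic functions on $\Omega$, and the inclusion $E^2\subset L^4(\Omega)$ is bounded (Carleman's inequality).
* **(F2)** A function $\phi\in L^2(\partial\Omega)$ lies in $E^2$ if and only if $\oint f\phi\,d\zeta=0$ for all $f\in E^2$.
* **(F3)** The Cauchy operator $\mathcal C$ is a bounded idempotent on $L^2(\partial\Omega,ds)$ with range $E^2$, and $\mathcal C-\mathcal C^*$ has a smooth kernel (Kerzman–Stein).
* **(F4)** Every $u\in\mathcal U$ has the form $u_t+2\operatorname{Re}h$ with $t\in\mathbb R^g$ and $h\in\mathcal O$.

By (F1) and approximation, Green's formula holds in the form
$$
\frac1{2\pi i}\oint v f_1f_2\,d\zeta=\int_\Omega\bar\partial v\,f_1f_2\,dA,\qquad v\in\mathcal U,\quad f_1,f_2\in E^2.\tag{4}
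$$

For $u\in\mathcal U$, let $E_u$ be $E^2$ with the norm of $L^2(e^u ds)$, and let $S_u$ be its reproducing kernel. Thus $S_t=S_{u_t}$.

Let $A_u$ be the Toeplitz operator on $E_0$ with symbol $e^u$. It is invertible, and $S_u(\cdot,y)=A_u^{-1}S_0(\cdot,y)$. Hence $u\mapsto S_u(\cdot,y)\in E^2$ is *smooth*, by which we mean smooth on each finite-dimensional subspace of $\mathcal U$. We write $\nabla_v$ for the derivative with respect to $u$ in the direction $v\in\mathcal U$.

For $y\in\Omega$, define the Garabedian kernel on $\partial\Omega$ by
$$
L_u(\zeta,y)=\overline{\nu(\zeta)}\,e^{u(\zeta)}\,\overline{S_u(\zeta,y)}.\tag{5}
$$
For $f\in E^2$ we have $\frac1{2\pi i}\oint fL_u(\cdot,y)\,d\zeta=f(y)$. By Cauchy's formula and (F2),
$$
L_u(x,y)=\frac1{x-y}+\ell_u(x,y),\qquad \ell_u(\cdot,y)\in E^2 .
$$
This formula extends $L_u(\cdot,y)$ to $\Omega\setminus\{y\}$. For $x,y\in\Omega$, put
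$$
\Lambda_u(x,y)=\begin{cases}L_u(x,y),&x\ne y,\\ \ell_u(y,y),&x=y.\end{cases}
$$

**Lemma 1.** *Let $F\in\mathcal O$ have no zeros in $\overline\Omega$, and let $\tilde u=u+\log|F|^2$. Then*
$$
S_{\tilde u}(x,y)=\frac{S_u(x,y)}{F(x)\overline{F(y)}},\qquad
\Lambda_{\tilde u}(x,y)=\begin{cases}\dfrac{F(x)}{F(y)}\,\Lambda_u(x,y),&x\ne y,\\[8pt] \Lambda_u(y,y)+\dfrac{F'(y)}{F(y)},&x=y.\end{cases}
$$

*Proof.* Multiplication by $F$ is unitary from $E_{\tilde u}$ onto $E_u$, which gives the first formula. Then (5) gives $L_{\tilde u}(x,y)=F(x)L_u(x,y)/F(y)$ for $x\in\partial\Omega$, and hence for $x\in\Omega\setminus\{y\}$. Comparing constant terms of the Laurent expansions at $x=y$ gives the last formula. ∎

**Lemma 2.** *For $u,v\in\mathcal U$ and $x,y\in\Omega$,*
$$
\nabla_v\Lambda_u(x,y)=\big\langle\partial v,\ S_{-u}(\cdot,x)\,S_u(\cdot,y)\big\rangle_{A^2}.
$$

*Proof.* The functions $\dot\ell=\nabla_v\ell_u(\cdot,y)$ and $\dot S=\nabla_vS_u(\cdot,y)$ lie in $E^2$, and $\nabla_v\Lambda_u(x,y)=\dot\ell(x)$. Differentiating (5) gives
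$$
\dot\ell=\bar\nu\,e^u\,\overline{\big(vS_u(\cdot,y)+\dot S\big)}\quad\text{on }\partial\Omega .
$$
The reproducing property in $E_{-u}$ therefore gives
$$
\overline{\dot\ell(x)}=\frac1{2\pi i}\oint\big(v(\zeta)S_u(\zeta,y)+\dot S(\zeta)\big)S_{-u}(\zeta,x)\,d\zeta .
$$
The term containing $\dot S$ vanishes by (F2). Apply (4) to the other term and take complex conjugates, using $\overline{\bar\partial v}=\partial v$. ∎

Call a smooth function $\Phi:\mathcal U\to\mathbb C$ *invariant* if $\Phi(u+\log|F|^2)=\Phi(u)$ for all $u$ and all $F$ as in Lemma 1. Define its mean by
$$
\mathsf M\Phi=\int_{[0,1]^g}\Phi(u_t)\,dt .
$$
When $g=0$, this means $\Phi(0)$.

**Lemma 3.** *Let $\Phi$ be invariant and $v\in\mathcal U$. Then $u\mapsto\Phi(u+v)$ and $u\mapsto\Phi(-u)$ have the same mean as $\Phi$, and $\mathsf M(\nabla_v\Phi)=0$.*

*Proof.* Taking $F=\prod_k(z-a_k)^{n_k}$ shows that $t\mapsto\Phi(u_t)$ is $\mathbb Z^g$-periodic. By (F4), write $v=u_b+\log|e^h|^2$ with $b\in\mathbb R^g$. Then $\Phi(u_t+\varepsilon v)=\Phi(u_{t+\varepsilon b})$ for all real $\varepsilon$. The claims follow because Lebesgue measure on $\mathbb R^g/\mathbb Z^g$ is invariant under translation and reflection. ∎

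## 3. Proof of Theorem B

For $z,w\in\Omega^N$, put
$$
B_u(z,w)=\det[S_u(z_i,w_j)]\,\operatorname{per}[S_{-u}(z_i,w_j)].
$$
This is an invariant function of $u$ by Lemma 1. We must show that its mean is $\det[K(z_i,w_j)]$. Both sides vanish if two of the $w_j$ coincide, so fix distinct $w_1,\dots,w_N$.

**Step 1: reduction to Jacobians.** By (F1), $t\mapsto B_{u_t}(\cdot,w)$ is continuous with values in $A^2(\Omega)^{\otimes N}$.

The functions $\partial v$ with $v\in\mathcal U$ include $1/(z-a_k)$, and $h'$ for every $h\in\mathcal O$. Their complex span is therefore $\mathcal O$, which is dense in $A^2(\Omega)$. So it suffices to prove that, for $v_1,\dots,v_N\in\mathcal U$,
$$
\mathsf M\big\langle\partial v_1\otimes\dots\otimes\partial v_N,\ B_u(\cdot,w)\big\rangle=\det[\partial v_i(w_j)].\tag{6}
$$
Indeed, the right side is the inner product of the same tensor with $z\mapsto\det[K(z_i,w_j)]$.

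Write $\nabla_i=\nabla_{v_i}$. Expand the determinant and the permanent. By Lemma 2, the inner product in (6) equals
$$
\sum_{\sigma,\tau\in\mathfrak S_N}\operatorname{sgn}\sigma\prod_{i=1}^N\nabla_i\Lambda_u(w_{\tau(i)},w_{\sigma(i)}).
$$
Substituting $\tau=\theta\sigma$ turns this into
$$
\sum_{\theta\in\mathfrak S_N}J_\theta(u),\qquad J_\theta=\det[\nabla_i\phi_j^\theta]_{i,j},\qquad \phi_j^\theta(u)=\Lambda_u(w_{\theta(j)},w_j).
$$

We use the classical fact that a Jacobian is a divergence. Let $\phi_1,\dots,\phi_N$ be smooth, and let $\operatorname{Cof}_{ik}$ be the cofactors of the matrix $[\nabla_i\phi_j]$. The $\nabla_i$ commute, so $\sum_i\nabla_i\operatorname{Cof}_{ik}=0$ (Piola's identity). Hence, for each $k$,
$$
\det[\nabla_i\phi_j]=\sum_i\nabla_i\big(\phi_k\operatorname{Cof}_{ik}\big).
$$
With Lemma 3 this gives the following principle.

> $(*)$ If, for some $k$, the functions $\phi_k\operatorname{Cof}_{ik}$ $(1\le i\le N)$ are all invariant, then $\det[\nabla_i\phi_j]$ has mean zero.

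**Step 2: $\theta\ne\mathrm{id}$.** Choose $k$ with $\theta(k)\ne k$. Replace $u$ by $u+\log|F|^2$, and put $c_j=F(w_{\theta(j)})/F(w_j)$. By Lemma 1:

* if $\theta(j)\ne j$, then $\phi_j^\theta$ is multiplied by $c_j$;
* if $\theta(j)=j$, then $c_j=1$ and $\phi_j^\theta$ changes by an additive constant independent of $u$.

In both cases $\nabla_i\phi_j^\theta$ is multiplied by $c_j$. So $\phi_k^\theta\operatorname{Cof}_{ik}$ is multiplied by $\prod_jc_j=1$. By $(*)$, $\mathsf MJ_\theta=0$.

**Step 3: $\theta=\mathrm{id}$.** Write $\phi_j^{\mathrm{id}}(u)=\partial u(w_j)+r_j(u)$. Since $\partial\log|F|^2=F'/F$, Lemma 1 shows that each $r_j$ is invariant. We have
$$
J_{\mathrm{id}}=\det[\partial v_i(w_j)+\nabla_ir_j].
$$
Expand by multilinearity in the columns. Each term is the Jacobian of a family whose $j$-th member is either $u\mapsto\partial u(w_j)$ or $r_j$, and all entries of its Jacobian matrix are invariant.

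If the family contains some $r_k$, then $(*)$ applies with that $k$, and the term has mean zero. The only other term is the constant $\det[\partial v_i(w_j)]$. This proves (6), and hence Theorem B. ∎

## 4. Proof of inequality (2)

We first assume that $\Omega$ is regular and $\psi\in\mathcal O$. Fix $h\in\mathcal O$ and a number $\beta\ge\sup_\Omega|\bar\psi-h|$. We prove (2) with $\beta$ in place of $\delta$.

### 4.1 Hardy spaces

The trace formula in the next lemma is of Helton–Howe type. We include a proof.

**Lemma 4.** *Let $u\in\mathcal U$, and let $C_u$ be the self-commutator of multiplication by $\psi$ on $E_u$. Then $0\le C_u\le\beta^2I$ and $\operatorname{tr}C_u=\mathcal D$.*

*Proof.* Let $\Pi$ be the orthogonal projection of $L^2(e^uds)$ onto $E_u$. Then $C_u=\Pi\psi(I-\Pi)\bar\psi\,\Pi$. So, for $f\in E_u$,
$$
\langle C_uf,f\rangle=\|(I-\Pi)(\bar\psi-h)f\|^2\in[0,\beta^2\|f\|^2].
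$$

The adjoint of $\mathcal C$ in $L^2(e^uds)$ is $\mathcal C^\dagger=e^{-u}\mathcal C^*e^u$. The operator
$$
\mathcal C-\mathcal C^\dagger=e^{-u}\big([e^u,\mathcal C]+(\mathcal C-\mathcal C^*)e^u\big)
$$
has a smooth kernel by (F3), so it is of trace class. From $\Pi\mathcal C=\mathcal C$ and $\mathcal C\Pi=\Pi$ we get $\mathcal C-\Pi=\Pi(\mathcal C-\mathcal C^\dagger)$. Thus $\mathcal C-\Pi$ is of trace class, and cyclicity of the trace gives $\operatorname{tr}([\mathcal C-\Pi,\psi]\bar\psi)=0$.

Next, $\Pi\psi(I-\Pi)=[\Pi,\psi]$. Also, $[\mathcal C,\psi]$ has the smooth kernel $(\psi(\zeta)-\psi(z))/(\zeta-z)$ with respect to $d\zeta/2\pi i$. Therefore
$$
\operatorname{tr}C_u=\operatorname{tr}([\Pi,\psi]\bar\psi)=\operatorname{tr}([\mathcal C,\psi]\bar\psi)=\frac1{2\pi i}\oint\psi'\bar\psi\,d\zeta=\mathcal D.\qquad∎
$$

### 4.2 Exterior and symmetric powers

Let $\mathcal H$ be $A^2(\Omega)$ or one of the spaces $E_u$. Let $k$ be its kernel and $C$ the self-commutator of multiplication by $\psi$ on $\mathcal H$. Regard $\mathcal H^{\otimes N}$ as a space of functions on $\Omega^N$, and put
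$$
\Psi(z)=\psi(z_1)+\dots+\psi(z_N).
$$
Multiplication by $\Psi$ has self-commutator $\sum_jC^{(j)}$, where $C^{(j)}$ is $C$ acting on the $j$-th factor.

The antisymmetric subspace $\bigwedge^N\mathcal H$ and the symmetric subspace $\operatorname{Sym}^N\mathcal H$ reduce multiplication by $\Psi$. Their reproducing kernels are $\frac1{N!}\det[k(z_i,w_j)]$ and $\frac1{N!}\operatorname{per}[k(z_i,w_j)]$, respectively.

We use three such spaces.

| Space | Multiplication by $\Psi$ | Kernel at $w\in\Omega^N$ |
|---|---|---|
| $\mathcal A=\bigwedge^NA^2(\Omega)$ | $\mathbf T$ | $k_w$ |
| $\mathcal F_t=\bigwedge^NE_{u_t}$ | $X_t$ | $k'_{t,w}$ |
| $\mathcal B_t=\operatorname{Sym}^NE_{-u_t}$ | $Y_t$ | $k''_{t,w}$ |

For a positive compact $C$, the norm of $\sum_jC^{(j)}$ on $\bigwedge^N\mathcal H$ is the sum of the $N$ largest eigenvalues of $C$. On $\operatorname{Sym}^N\mathcal H$ it is $N\|C\|$. Hence Lemma 4 gives
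$$
[X_t^*,X_t]\le pI,\qquad [Y_t^*,Y_t]\le qI,\qquad\text{where } p=\min(\mathcal D,N\beta^2),\quad q=N\beta^2.\tag{7}
$$

Form the Hilbert space
$$
\mathcal K=\int_{[0,1]^g}^\oplus\mathcal F_t\otimes\mathcal B_t\,dt .
$$
Its fibres are one vector space carrying uniformly equivalent inner products that depend continuously on $t$. Let $X$ and $Y$ act fibrewise as $X_t\otimes I$ and $I\otimes Y_t$. Then $X$ commutes with $Y$ and with $Y^*$.

Define
$$
Vk_w=\sqrt{N!}\,\big(k'_{t,w}\otimes k''_{t,w}\big)_t .
$$
Theorem B says precisely that $\langle Vk_w,Vk_z\rangle=\langle k_w,k_z\rangle$ for all $z,w$. So $V$ extends to an isometry from $\mathcal A$ into $\mathcal K$.

Each kernel at $w$ is an eigenvector of the adjoint of multiplication by $\Psi$, with eigenvalue $\overline{\Psi(w)}$. Hence
$$
X^*V=V\mathbf T^*=Y^*V .
$$
Put $Z=aX+bY$, where $a=q/(p+q)$ and $b=p/(p+q)$. Since $a+b=1$, we have $Z^*V=V\mathbf T^*$, and so $\mathbf T=V^*ZV$. For a unit vector $\mathbf f\in\mathcal A$, it follows that
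$$
\begin{aligned}
\|\mathbf T\mathbf f\|^2-\|\mathbf T^*\mathbf f\|^2
&\le\|ZV\mathbf f\|^2-\|Z^*V\mathbf f\|^2\\
&=\big\langle\big(a^2[X^*,X]+b^2[Y^*,Y]\big)V\mathbf f,V\mathbf f\big\rangle\\
&\le a^2p+b^2q=\Big(\frac1p+\frac1q\Big)^{-1},
\end{aligned}
$$
where the last inequality is (7).

Take $\mathbf f=(N!)^{-1/2}\det[f_j(z_i)]$, with $f_1,\dots,f_N$ orthonormal in $A^2(\Omega)$. The left side is then
$$
\sum_j\langle[T_\psi^*,T_\psi]f_j,f_j\rangle=\sum_j\|Hf_j\|^2 .
$$
This proves (2), with $\beta$ in place of $\delta$, in the regular case.

### 4.3 Arbitrary domains

Let $\Omega$ and $\psi$ be as in Theorem A. Fix $\beta>\delta$ and a holomorphic $h$ with $|\bar\psi-h|\le\beta$ on $\Omega$. Let $\Gamma$ be the right side of (2) with $\beta$ in place of $\delta$.

Exhaust $\Omega$ by increasing regular domains $\Omega_n\Subset\Omega$, and let $H_n$ be the Hankel operator of $\psi$ on $\Omega_n$. The bound of §4.2 is nondecreasing in $\mathcal D$, so $\Sigma_N(\Omega_n)\le\Gamma$ for all $n$.

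Let $f_1,\dots,f_m$ be orthonormal in $A^2(\Omega)$, with $m\le N$. The Gram matrix of their restrictions to $\Omega_n$ is at most $I$. A unitary change of the family makes these restrictions orthogonal with norms at most $1$, and it leaves $\sum_j\|H_nf_j\|^2$ unchanged. Hence
$$
\sum_j\|H_nf_j\|^2\le\Gamma .
$$

Extend $H_nf_j$ by zero to $\Omega$, and pass to weak limits $U_j\in L^2(\Omega)$ along a subsequence. Then $\bar\partial U_j=\overline{\psi'}f_j$ in $\Omega$ and $\sum_j\|U_j\|^2\le\Gamma$. Since $Hf_j$ is the solution of least norm, $\sum_j\|Hf_j\|^2\le\Gamma$. Letting $\beta\downarrow\delta$ proves (2). ∎

## 5. Area, stability and equality

The next lemma is the Ahlfors–Beurling argument [AB] with the remainder kept.

**Lemma 5.** *If $W=\psi(\Omega)$ has finite area, then*
$$
\delta\le\Big(1-\frac{\alpha(W)^2}{16}\Big)\sqrt{\frac{|W|}\pi}.
$$

*Proof.* By scaling, assume $|W|=\pi$. Let
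$$
\gamma(z)=\int_W\frac{dA(\zeta)}{z-\zeta}.
$$
Then $\bar\partial\gamma=1$ on the open set $W$, so $h=\bar\psi-\gamma\circ\psi$ is holomorphic on $\Omega$. Thus $\delta\le\sup|\gamma|$.

To bound $|\gamma|$ at a given point, translate and rotate $W$ so that the point is $0$ and $|\gamma(0)|=\int_Wk\,dA$, where $k(\zeta)=\operatorname{Re}(1/\zeta)$. For $c>0$, the set $\{k>c\}$ is a disc of radius $1/(2c)$. So the decreasing rearrangement of $k_+$ with respect to $dA$ is $r\mapsto1/(2\sqrt r)$.

Let $B=\{k>1/2\}$, a disc of area $\pi$, and put
$$
m=|B\setminus W|/\pi=|W\setminus B|/\pi\ge\alpha(W)/2 .
$$
Estimating the integrals over $W\cap B$ and $W\setminus B$ separately gives
$$
\int_Wk\,dA\le\int_0^{1-m}\frac{dr}{2\sqrt r}+\int_1^{1+m}\frac{dr}{2\sqrt r}=\sqrt{1-m}+\sqrt{1+m}-1\le1-\frac{m^2}4.\qquad∎
$$

**Proof of Theorem A(a)–(c).** Inequality (2) gives
$$
\|H\|^2\le\frac{\delta^2}2,\qquad \Sigma_N\le\Big(\frac1{\mathcal D}+\frac1{N\delta^2}\Big)^{-1}.
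$$
If $|W|<\infty$, Lemma 5 gives $\delta^2\le\kappa|W|/\pi\le\kappa\mathcal D$ with $\kappa\le1$. Substituting proves all the stated bounds. If $\mathcal D<\infty$, then $\sup_N\Sigma_N\le\mathcal D$, so $H$ is Hilbert–Schmidt. ∎

For the equality case we need a standard formula. Suppose $|\Omega|<\infty$. Let $G:L^2(\Omega)\to H^1_0(\Omega)$ be the inverse of $-\partial\bar\partial$ with Dirichlet boundary conditions, and put $\eta=G1$.

For $f\in A^2(\Omega)$, the function $U=-\partial Gf$ solves $\bar\partial U=f$. It is orthogonal to $A^2(\Omega)$, because it is a limit of functions $\partial\phi$ with $\phi\in C_c^\infty(\Omega)$. So $U=H_{\bar z}f$. The kernel of $G$ is symmetric and nonnegative, and $2|f(z)f(w)|\le|f(z)|^2+|f(w)|^2$. Therefore
$$
\|H_{\bar z}f\|^2=\langle Gf,f\rangle\le\int_\Omega\eta\,|f|^2\,dA.\tag{8}
$$

**Proof of Theorem A(d).** Equality in (3), together with (2), forces $\delta^2\ge\mathcal D$. By Lemma 5, $\alpha(W)=0$ and $|W|/\pi=\mathcal D$.

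The second equality says that almost every point of $W$ has exactly one preimage. Since $\psi$ is an open map, it is injective. The first equality, with $W$ open, says that $W$ is an open disc minus a relatively closed null set $Q$.

The map $f\mapsto(f\circ\psi)\psi'$ is unitary from $L^2(W)$ onto $L^2(\Omega)$ and intertwines the Hankel operators. After an affine change of variable, we may therefore assume $\psi=z$ and $\Omega=\mathbb D\setminus Q$.

Suppose $\lambda_1=1/2$, and let $f$ be a corresponding unit eigenvector. Domain monotonicity gives $\eta\le1-|z|^2$. Adding (8) to the bound $\|H_{\bar z}f\|^2\le\int|z|^2|f|^2dA$ gives
$$
1=2\|H_{\bar z}f\|^2\le\int_\Omega(\eta+|z|^2)|f|^2\,dA\le1 .
$$
Hence $\eta=1-|z|^2$ almost everywhere in $\Omega$.

The zero extension of $\eta\in H_0^1(\Omega)$ has a quasi-continuous representative that vanishes quasi-everywhere outside $\Omega$ [HP, §3.3]. Since $|Q|=0$, this representative agrees with the continuous function $(1-|z|^2)_+$ almost everywhere, and hence quasi-everywhere. That function is positive on $Q$, so $Q$ is polar.

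Conversely, relatively closed polar sets are removable for $A^2$ [Ca]. In that case all the eigenvalues are those of the disc. ∎

**Corollary 6.** *Let $\Omega$ be a domain of finite area and $B$ a disc of the same area. Let $\rho$ be the torsional rigidity and $\mu_1$ the first Dirichlet eigenvalue of the Laplacian. Then*
$$
\rho(\Omega)\le\Big(1-\frac{\alpha(\Omega)^2}{16}\Big)^2\rho(B),\qquad
\mu_1(\Omega)\ge\Big(1-\frac{\alpha(\Omega)^2}{16}\Big)^{-1}\mu_1(B).
$$

*Proof.* We have $\rho(\Omega)=\int_\Omega\eta\,dx\,dy$ and $\rho(B)=|\Omega|^2/2\pi$. The identity in (8) with $f=1$ gives $\rho(\Omega)\le|\Omega|\,\|H_{\bar z}\|^2$. Theorem A(c) now gives the first inequality. The second follows from the Kohler-Jobin inequality $\rho(\Omega)\mu_1(\Omega)^2\ge\rho(B)\mu_1(B)^2$; see [Br]. ∎

Quadratic stability for these two inequalities was proved in all dimensions in [BDV] with a non-explicit constant, and in [Ef] with a computable one. Corollary 6 gives a simple numerical constant in the plane.

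## 6. Proof of Theorem C

Fix $u\in\mathcal U$, and let $f$ be the centred Gaussian analytic function with covariance $S_u$. Its zeros are almost surely simple [HKPV, Lemma 2.4.1]. By the Kac–Rice formula [HKPV, Corollary 3.4.2], their $N$-point intensity with respect to $dA$, at distinct points $z_1,\dots,z_N$, is
$$
R_u(z)=\frac{\operatorname{per}\operatorname{Cov}\big(f'(z_1),\dots,f'(z_N)\mid f(z_1)=\dots=f(z_N)=0\big)}{\det[S_u(z_i,z_j)]}.\tag{9}
$$

As on the annulus [KS], conditioning shifts the weight. Put $p(\zeta)=\prod_j(\zeta-z_j)$. Let $v$ be the harmonic function on $\Omega$ with boundary values $\log|p|^2$. The boundary and the data are real-analytic, so $v\in\mathcal U$. Put $\tilde u=u+v$.

The conditional covariance of $f$ is the reproducing kernel of the subspace $pE^2\subset E_u$. Multiplication by $p$ is an isometry from $E_{\tilde u}$ onto this subspace, so that kernel is $p(x)\overline{p(y)}S_{\tilde u}(x,y)$. The numerator in (9) is therefore
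$$
\prod_j|p'(z_j)|^2\cdot\operatorname{per}[S_{\tilde u}(z_i,z_j)].\tag{10}
$$

We claim that
$$
\det[S_u(z_i,z_j)]\cdot\det[S_{-\tilde u}(z_i,z_j)]=\prod_j|p'(z_j)|^2.\tag{11}
$$
To prove this, consider $q_j=p\,L_u(\cdot,z_j)\in E^2$. These functions satisfy $q_j(z_j)=p'(z_j)$, and $q_j(z_i)=0$ for $i\ne j$. On $\partial\Omega$ we have $|p|^2e^{-\tilde u}=e^{-u}$. By (5) and (F2), for all $h\in E^2$,
$$
\langle q_j,q_k\rangle_{E_{-\tilde u}}=S_u(z_j,z_k),\qquad
\langle ph,q_j\rangle_{E_{-\tilde u}}=\frac1{2\pi i}\oint h\,S_u(\cdot,z_j)\,d\zeta=0 .
$$
So the $q_j$ lie in the $N$-dimensional space $E_{-\tilde u}\ominus pE^2$, which is spanned by the kernels $k_i=S_{-\tilde u}(\cdot,z_i)$. For two $N$-tuples in an $N$-dimensional Hilbert space,
$$
\det[\langle q_i,q_j\rangle]\cdot\det[\langle k_i,k_j\rangle]=\big|\det[\langle q_j,k_i\rangle]\big|^2 .
$$
Since $\langle q_j,k_i\rangle=q_j(z_i)$, this is (11).

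Combining (9), (10) and (11) gives
$$
R_u(z)=\det[S_{-\tilde u}(z_i,z_j)]\,\operatorname{per}[S_{\tilde u}(z_i,z_j)]=B_{-u-v}(z,z).
$$
Here $v$ depends on $z$ but not on $u$. By Tonelli's theorem, the $N$-point intensity of the process in Theorem C is the mean of $R_u(z)$. Lemma 3 and Theorem B give
$$
\mathsf M R_u(z)=\mathsf M B_{-u-v}(z,z)=\mathsf M B_u(z,z)=\det[K(z_i,z_j)].
$$
This holds for every $N$, so the process is determinantal with kernel $K$. ∎
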